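\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{enumerate}

\newcommand*{\R}{\mathbb{R}}
\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\C}{\mathbb{C}}
\newcommand*{\DD}{\mathcal{D}}
\newcommand*{\EE}{\mathcal{E}}
\newcommand*{\KK}{\mathcal{K}}
\newcommand*{\UU}{\mathcal{U}}
\newcommand*{\SLt}{\widetilde{\mathrm{SL}}_2(\R)}
\newcommand*{\defeq}{\mathrel{:=}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Optimal factorization]{Optimal factorization in smooth group representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We sharpen the identification of smooth representations of a locally compact group $G$ with essential modules over the convolution algebra $\DD(G)$. A bornological module comes from a smooth representation if and only if each bounded subset lies in a set $f_1*T+f_2*T$ with $T$ bounded. We show that a single test function with arbitrarily small support always suffices if and only if the identity component of $G$ is generated by compact subgroups. For this we prove a Titchmarsh theorem for the universal covering group of $\mathrm{SL}_2(\R)$, which answers a question of Garncarek. We also obtain factorization with one summand for Banach representations of Lie groups, and we prove a conjecture of Chaves, Debrouwere, Hern\'andez Alvarado, Vindas and Zamora on representations of exponential type.
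\end{abstract}

\subjclass[2020]{22D12, 22E45, 43A10, 46A17}
\keywords{smooth representation, essential module, strong factorization, theorem of supports}

\maketitle

\section{Introduction}

In a smooth representation of a totally disconnected group, every bounded set is fixed by an idempotent test function. For other locally compact groups, factorization theorems take the place of this fact. Ralf Meyer proves in~\cite{Meyer} that the smooth representations of a locally compact group $G$ on bornological vector spaces are the same as the \emph{essential} modules over the convolution algebra $\DD(G)$ of test functions. These are the modules $V$ for which the action $\DD(G)\mathbin{\hat\otimes}V\to V$ is a bornological quotient map. Thus the vectors in a bounded set are infinite sums of products $f*w$, with uniform bounds. We determine how many products are really needed.

Jacques Dixmier and Paul Malliavin show in~\cite{DM} that finitely many suffice for a smooth vector in a Fr\'echet representation of a Lie group. Their argument yields $2^{\dim G}$ summands. They reduce this number to one if the Lie algebra is spanned by generators of circle subgroups. Meyer extends the finiteness statement to his setting. Gal Dor (\cite{Dor}) makes it uniform on bounded sets and thus removes the completion from Meyer's theorem for Lie groups. Our main result gives the optimal number of summands for each locally compact group. Let $G_0$ denote the identity component of $G$.

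\begin{theorem}\label{the:main}
  Let $G$ be a locally compact group.
  \begin{enumerate}[(a)]
  \item A bornological left $\DD(G)$-module $V$ comes from a smooth representation if and only if for each bounded subset $S\subseteq V$ there are $f_1,f_2\in\DD(G)$ and a bounded subset $T\subseteq V$ with
    \[
    S\subseteq f_1*T+f_2*T.
    \]
    In that case, $f_1$ and $f_2$ may be chosen with support in any given neighborhood $U$ of the identity.
  \item One can achieve $f_2=0$ for all smooth representations $V$ and all $S$ and $U$ if and only if $G_0$ is generated by its compact subgroups.
  \item If $G$ is connected and not generated by its compact subgroups, then some smooth representation $V$ on a Fr\'echet space contains a vector that is not of the form $f*w$ for any $f\in\DD(G)$, $w\in V$.
  \end{enumerate}
\end{theorem}

By~(c), the support condition in~(b) is irrelevant for connected groups. It cannot be omitted in general: we shall see that one summand with unrestricted support always suffices for $\R\rtimes\{\pm2^n\mid n\in\Z\}$.

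For~(a) we insert the Laplace operator into an identity of Dixmier and Malliavin. This idea is due to Heiko Gimperlein, Bernhard Kr\"otz and Christoph Lienau. They carry it out for analytic vectors and indicate it for smooth vectors in a remark at the end of \cite[Section~5]{GKL}. So the bound two is implicit in their work for Fr\'echet representations of Lie groups. The sufficiency in~(b) follows the method of \cite[Section~4]{DM}. The main new assertions are the necessity in~(b) and statement~(c).

A connected group that is not generated by compact subgroups maps onto $\R$ or onto the universal covering group $\SLt$ of $\mathrm{SL}_2(\R)$. The first case is easy because Fourier transforms of test functions have complex zeros. The second case needs a global argument, since $\SLt$ is locally isomorphic to a group for which one summand suffices. We use its action on the line $\R$, viewed as the universal cover of the projective line. For a non-zero complex measure $\mu$ with compact support, let
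\[
M_\mu(x)\defeq\max\{g(x)\mid g\in\supp\mu\},\qquad x\in\R.
\]

\begin{theorem}\label{the:supports}
  Let $\mu$ and $\nu$ be non-zero complex measures with compact support on $\SLt$. Then $\mu*\nu\ne0$ and $M_{\mu*\nu}=M_\mu\circ M_\nu$.
\end{theorem}

For the group $\R$, this is Titchmarsh's convolution theorem. {\L}ukasz Garncarek proves in~\cite{Garncarek} that the compactly supported measures on a simply connected supersolvable Lie group form an algebra without zero divisors. His Question~2 asks whether there are zero divisors for $\SLt$. Theorem~\ref{the:supports} shows that there are none.

The obstruction to one summand disappears under growth conditions. Let $G$ be a connected Lie group and let $|x|$ be the distance from $x$ to~$1$ for an invariant Riemannian metric. Let $\KK(G)$ be the convolution algebra of smooth functions whose left and right invariant derivatives of all orders are $O(e^{-c|x|})$ for every $c$. A continuous representation on a Fr\'echet space $E$ has \emph{exponential type} if for each $v\in E$ and each continuous seminorm $p$ there is $c$ with $p(xv)=O(e^{c|x|})$. Then $\KK(G)$ acts by continuous operators on the Fr\'echet space $E^\infty$ of smooth vectors.

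\begin{theorem}\label{the:growth}
  Let $E$ be a continuous representation of a Lie group $G$ on a Fr\'echet space and let $S\subseteq E^\infty$ be bounded.
  \begin{enumerate}[(a)]
  \item If $E$ is a Banach space, then $S=f*T$ for a bounded subset $T\subseteq E^\infty$ and some $f\in\DD(G)$ with arbitrarily small support.
  \item If $G$ is connected and $E$ has exponential type, then $S=f*T$ for a bounded subset $T\subseteq E^\infty$ and some $f\in\KK(G)$.
  \end{enumerate}
\end{theorem}

Statement~(b) is Conjecture~1.3 of Santiago Chaves, Andreas Debrouwere, Alberto Hern\'andez Alvarado, Jasson Vindas and Rafael Zamora (\cite{CDHVZ}), who prove it for exponential solvable groups.

Our results concern all smooth representations of a group at once. We do not decide for which groups each individual test function is a single convolution product. This holds for $\R$ (\cite{Yul}) and fails for $\R^2$ (\cite{DM}). Nor do we classify the disconnected groups for which one summand with unrestricted support suffices.

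\section{Functions of the Laplace operator}

\subsection{Preliminaries}\label{sec:prelim}

We follow the conventions of~\cite{Meyer}. Bornological vector spaces are complete and convex, and $V_S$ is the Banach space spanned by a bounded complete disk $S\subseteq V$. Fr\'echet spaces carry the von Neumann bornology. A left Haar measure embeds $\DD(G)$ in the algebra $\EE'(G)$ of compactly supported distributions. The latter acts on any smooth representation, and we write this action as $D*v$. For a Lie group, $\UU(G)\subseteq\EE'(G)$ is the universal enveloping algebra.

A representation $V$ of a Lie group is smooth if for all $S$ and all $\chi\in\DD(G)$ there is a bounded complete disk $T$ such that $v\mapsto[x\mapsto\chi(x)\,xv]$ is a bounded map $V_S\to\DD(G,V_T)$. On Fr\'echet spaces this is the usual notion. For all locally compact groups, the regular representation on $\DD(G)$ is smooth, and smoothness is preserved by pull-back along continuous homomorphisms and by compact induction (\cite[Section~3]{Meyer}).

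The following reduction to Lie groups will be used several times. Any locally compact group $G$ has an open almost connected subgroup $G_1$, and $G_1$ has arbitrarily small compact normal subgroups $k$ for which $G_1/k$ is a Lie group (\cite{MZ}). The subgroup $G_0k$ is open, and
\begin{equation}\label{eq:reduction}
  L\defeq G_0k/k\cong G_0/(G_0\cap k)
\end{equation}
is a connected Lie group. A bounded subset of a smooth representation $V$ lies in the fixed point space $V^k$ for all small $k$, and $L$ acts smoothly on $V^k$ (\cite[Section~3.4]{Meyer}). There are embeddings $\DD(L)\subseteq\DD(G)$ and $\EE'(L)\subseteq\EE'(G)$ compatible with the actions on $V^k$. Given a neighborhood $U$ of $1$ in $G$, we may arrange that $U$ contains the preimage of a neighborhood of $1$ in $L$.

\subsection{A decomposition of the constant function}

Let $\hat\varphi(\lambda)\defeq\int\varphi(t)e^{-i\lambda t}\,dt$. The next lemma is a quantitative form of the construction in~\cite{DM}. The estimate for the remainder $\psi$ is important for us.

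\begin{lemma}\label{lem:line}
  For each $\epsilon>0$ there are $C,c>0$ with the following property. Let $r\ge1$, let $r_j\ge rj^4$ for all $j\ge1$, and put
  \[
  P(\lambda)\defeq\prod_{j=1}^\infty(1+\lambda^2/r_j^2).
  \]
  Then there are even $\varphi,\psi\in\DD(\R)$ supported in $[-\epsilon,\epsilon]$ such that $P\hat\varphi+\hat\psi=1$ and $|\hat\psi(\lambda)|\le C\exp\bigl(-c\sqrt{r+|\lambda|}\bigr)$ for real $\lambda$.
\end{lemma}

\begin{proof}
  Constants in this proof depend only on $\epsilon$. Comparison with an integral gives
  \begin{equation}\label{eq:P}
    |P(\lambda)|\le\exp(C|\lambda|^{1/4}),\qquad\lambda\in\C.
  \end{equation}
  Fix an even Gevrey function $\chi$ supported in $[-\epsilon,\epsilon]$, equal to $1$ near $0$, with $|\hat\chi(s)|\le Ce^{-\sqrt{|s|}}$ on $\R$. Let $\varphi$ be the product of $\chi$ with the inverse Fourier transform of $1/P$. It is smooth because $1/P$ is rapidly decreasing. Put $\Psi\defeq1-P\hat\varphi$.

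  Fix $\lambda\in\R$ and let $\rho\defeq(r+|\lambda|)/4$. On the complex disk $|z-\lambda|\le\rho$ we have $\re z^2\ge-r^2/4$ and hence $|P(z)|\ge\prod(1-1/(4j^8))\ge1/2$. Let $p_N$ be the Taylor polynomial of degree less than $N$ of $s\mapsto1/P(\lambda-s)$. Cauchy's estimates, applied separately for $|s|\le\rho/2$ and $|s|\ge\rho/2$, give
  \[
  |1/P(\lambda-s)-p_N(s)|\le5(2|s|/\rho)^N,\qquad s\in\R.
  \]
  Since $\chi=1$ near $0$, we have $\int\hat\chi p_N=2\pi p_N(0)=2\pi/P(\lambda)$. Therefore,
  \[
  |\Psi(\lambda)|
  =\frac{P(\lambda)}{2\pi}\biggl|\int\hat\chi(s)\Bigl(\frac1{P(\lambda-s)}-p_N(s)\Bigr)ds\biggr|
  \le P(\lambda)\,(C'N^2/\rho)^N
  \]
  for all $N\ge1$. Take $N\defeq\max\{1,\lfloor\sqrt{\rho/(eC')}\rfloor\}$ and use~\eqref{eq:P} to obtain the asserted estimate for $\Psi$. The function $\Psi$ is even and entire of exponential type at most $\epsilon$. By the Paley--Wiener Theorem, $\Psi=\hat\psi$ with $\psi$ as required.
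\end{proof}

\subsection{From the line to a Lie group}

Let $G$ be a connected Lie group with a basis $X_1,\dots,X_d$ of its Lie algebra and let $\Delta\defeq-\sum X_j^2\in\UU(G)$. Left convolution by $\Delta$ is a right invariant elliptic operator. It is non-negative and essentially self-adjoint on $\DD(G)\subseteq L^2(G)$. The operator $\cos(t\sqrt\Delta)$ enlarges supports by at most $|t|$ in the right invariant metric for which the $X_j$ are orthonormal (\cite{Chernoff,CGT}). We use this metric to define $|x|$. The following lemma is a variant of the kernel estimates in~\cite{CGT,GKL}.

\begin{lemma}\label{lem:transfer}
  For each even $\phi\in\KK(\R)$ there is a unique $\phi_G\in\KK(G)$ with $\hat\phi(\sqrt\Delta)h=\phi_G*h$ for all $h\in\DD(G)$. The map $\phi\mapsto\phi_G$ is an algebra homomorphism. If $\supp\phi\subseteq[-\epsilon,\epsilon]$, then $\phi_G$ is supported in $\{|x|\le\epsilon\}$. For each $D\in\UU(G)$ there are $C,m$, independent of $\phi$, with
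  \begin{equation}\label{eq:kernel}
    |D*\phi_G(x)|\le Ce^{C|x|}\sup_{\lambda\in\R}(1+|\lambda|)^m|\hat\phi(\lambda)|.
  \end{equation}
\end{lemma}

\begin{proof}
  Using a parametrix, write $\delta_1=\Delta^l*u_1+u_2$ for some large $l$ and compactly supported $u_1,u_2\in L^2(G)$. Put
  \[
  \phi_G\defeq\Delta^l\hat\phi(\sqrt\Delta)u_1+\hat\phi(\sqrt\Delta)u_2.
  \]
  Functions of $\Delta$ commute with right convolutions, so that $\phi_G*h=\hat\phi(\sqrt\Delta)h$. This property determines $\phi_G$. The formula $\hat\phi(\sqrt\Delta)=\int\phi(t)\cos(t\sqrt\Delta)\,dt$ gives the assertion about supports.

  The spectral theorem bounds each $\|\Delta^n*\phi_G\|_2$ by a supremum as in~\eqref{eq:kernel}. Elliptic regularity bounds $|D*u(1)|$ by finitely many norms $\|\Delta^n*u\|_2$. Apply this to right translates of $\phi_G$. Since the modular function grows at most exponentially, we get~\eqref{eq:kernel}.

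  To estimate $\phi_G$ on $\{|x|>n\}$ we may multiply $\phi$ by an even cut-off function that vanishes for $|t|\le n-1$ and equals $1$ for $|t|\ge n$. The supremum in~\eqref{eq:kernel} then becomes $O(e^{-cn})$ for every $c$. Left invariant derivatives are combinations of right invariant ones with coefficients of at most exponential growth. Hence $\phi_G\in\KK(G)\subseteq L^1(G)$. Multiplicativity now follows from that of the functional calculus.
\end{proof}

\section{Factorization in smooth representations}

\subsection{Two summands}

\begin{proposition}\label{pro:two}
  Let $V$ be a smooth representation of a connected Lie group $G$, let $S\subseteq V$ be a bounded complete disk, $U$ a neighborhood of $1$ and $\eta>0$. There are even $\varphi,\psi\in\DD(\R)$ and a series $Q=\sum_{n\ge0}a_n\Delta^n$, which converges in $\Hom(V_S,V_T)$ for some bounded complete disk $T$, such that $\varphi_G$ and $\psi_G$ are supported in $U$, $\|\psi_G\|_1\le\eta$, and
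  \begin{equation}\label{eq:two}
    v=\varphi_G*Qv+\psi_G*v\qquad\text{for all $v\in V_S$.}
  \end{equation}
\end{proposition}

\begin{proof}
  Choose $\epsilon$ with $\{|x|\le\epsilon\}\subseteq U$ and $\chi\in\DD(G)$ equal to $1$ near this ball. Let $T$ be associated to $S$ and $\chi$ by the definition of smoothness. Then each $\Delta^n$ is a bounded map $V_S\to V_T$, say, of norm at most $C_n\ge1$.

  We apply Lemma~\ref{lem:line}. By~\eqref{eq:kernel}, we can fix $r\ge2$ so large that $\|\psi_G\|_1\le\eta$ for any admissible sequence $(r_j)$. Write $P(\lambda)=\sum a_n\lambda^{2n}$. The coefficient $a_n$ is the $n$th elementary symmetric function of the numbers $r_j^{-2}$, whose sum is at most $1$. Hence $0\le a_n\le\sum_{j\ge n}r_j^{-2}$ for $n\ge1$. Let $(r_j)$ grow so fast that $a_n\le2^{-n}/C_n$ for $n\ge1$. Then the series $Q$ converges.

  Let $Q_N$ be its partial sums and $D_N\defeq\varphi_G*Q_N+\psi_G$. Convolution by $D_N$ is the function
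  \[
  \frac{\sum_{n\le N}a_n\lambda^{2n}}{P(\lambda)}\bigl(1-\hat\psi(\lambda)\bigr)+\hat\psi(\lambda)
  \]
  of $\sqrt\Delta$. These functions converge boundedly to $1$ on $\R$. Thus $\Delta^n*D_N*h\to\Delta^n*h$ in $L^2(G)$ for all $n$ and $h\in\DD(G)$. By elliptic regularity, $D_N*h(1)\to h(1)$. That is, $D_N\to\delta_1$ weakly, and the supports stay in $\{|x|\le\epsilon\}$. Hence $D_N*v\to v$ weakly in $V_T$ for $v\in V_S$. But $D_N*v$ converges to the right hand side of~\eqref{eq:two} in the norm of $V_{T'}$ for some bounded complete disk $T'\supseteq T$. The two limits agree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:main}(a)]
  If $V$ is a smooth representation, pass to the Lie group~\eqref{eq:reduction} and apply Proposition~\ref{pro:two} to $V^k$. Conversely, the condition in~(a) says that $S$ lies in the image of the bounded subset $f_1\otimes T+f_2\otimes T$ of $\DD(G)\mathbin{\hat\otimes}V$. So $V$ is essential and comes from a smooth representation by \cite[Theorem~1.1]{Meyer}.
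\end{proof}

We also recover Dor's description of smooth representations by uncompleted tensor products, now for all locally compact groups.

\begin{corollary}
  For any smooth representation $V$ of $G$, the map from the algebraic balanced tensor product $\DD(G)\otimes_{\DD(G)}V$ to $V$ is bijective, with bounded inverse.
\end{corollary}

\begin{proof}
  By Theorem~\ref{the:main}(a), only injectivity remains to be checked. Suppose $\sum h_i*v_i=0$ for a finite sum. Factor the $h_i$ in the left regular representation as $h_i=f_1*Qh_i+f_2*h_i$, where $Qh_i=\lim Q_N*h_i$ with $Q_N\in\EE'(G)$. Then
  \[
  \sum h_i\otimes v_i=f_1\otimes\sum(Qh_i)*v_i+f_2\otimes\sum h_i*v_i.
  \]
  This vanishes because $\sum(Qh_i)*v_i=\lim Q_N*\sum h_i*v_i=0$.
\end{proof}

\subsection{Representations with growth conditions}

The functions $\varphi_G$ and $\psi_G$ commute. If $\delta_1-\psi_G$ acts on $V$ with a bounded inverse $A$, then~\eqref{eq:two} therefore implies
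\begin{equation}\label{eq:one}
  v=\varphi_G*AQv\qquad\text{for all $v\in V_S$.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{the:growth}(a)]
  We may replace $G$ by $G_0$. Apply Proposition~\ref{pro:two} to $V=E^\infty$ with $U$ compact. For small $\eta$, the operator $B$ by which $\psi_G$ acts on $E$ has norm less than $1$. Since $B$ maps $E$ continuously into $E^\infty$, the operator $A\defeq(1-B)^{-1}=1+B(1-B)^{-1}$ restricts to a continuous operator on $E^\infty$. Now use~\eqref{eq:one}.
\end{proof}

For the second part of the theorem we extract a common factor from $\varphi$ and $\psi$. Entire functions with two-sided bounds on strips are used for the same purpose in~\cite{GKL,CDHVZ}.

\begin{lemma}\label{lem:common}
  For even $\varphi,\psi\in\DD(\R)$ there are even $\kappa,\varphi',\psi'\in\KK(\R)$ with $\varphi=\kappa*\varphi'$ and $\psi=\kappa*\psi'$.
\end{lemma}

\begin{proof}
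  The Fourier transform identifies $\KK(\R)$ with the space of entire functions that decrease rapidly on each horizontal strip. Consider the even entire function $h(\lambda)\defeq\int_0^1(1-\cos t\lambda)\,dt/t$. For real $x,y$ we have
  \[
  0\le h(x)\le\min\{x^2,C\log(1+|x|)\},\qquad
  |\re h(x+iy)-h(x)|\le\cosh y-1,
  \]
  and $h(x)=\log|x|+O(1)$ for $|x|\to\infty$. Choose $s_1\ge1$ and $s_{j+1}\ge2s_j$ so that
  \[
  |\hat\varphi(x+iy)|+|\hat\psi(x+iy)|\le(1+|x|)^{-j^2}
  \qquad\text{for $|x|\ge s_j$, $|y|\le j$.}
  \]
  Let $\Theta(\lambda)\defeq\sum_jh(\lambda/s_j)$. This function is entire, and $\re\Theta(x+iy)-\Theta(x)$ is bounded on each strip. We have $\Theta(x)/\log|x|\to\infty$ and $\Theta(x)\le CJ\log(1+|x|)+2$, where $J=J(x)$ is the number of $j$ with $s_j\le|x|$. So $e^{-\Theta}$ decreases rapidly on strips. So do $e^\Theta\hat\varphi$ and $e^\Theta\hat\psi$, because they are $O((1+|x|)^{CJ-J^2})$ there and $J\to\infty$. These three functions are the Fourier transforms of $\kappa$, $\varphi'$ and $\psi'$.
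\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:growth}(b)]
  Apply Proposition~\ref{pro:two} to $E^\infty$. Lemmas \ref{lem:transfer} and~\ref{lem:common} turn~\eqref{eq:two} into $v=\kappa_G*(\varphi'_G*Qv+\psi'_G*v)$. The vector in parentheses stays bounded in $E^\infty$ for $v\in S$.
\end{proof}

\subsection{Groups generated by compact subgroups}

The next lemma is a consequence of standard structure theory.

\begin{lemma}\label{lem:structure}
  The following are equivalent for a connected locally compact group $G$:
  \begin{enumerate}[(i)]
  \item $G$ is generated by its compact subgroups;
  \item there is no continuous homomorphism from $G$ onto $\R$ or onto $\SLt$;
  \item for each compact normal subgroup $k$ for which $L=G/k$ is a Lie group, the Lie algebra $\mathfrak l$ of $L$ is spanned by the Lie algebras of circle subgroups.
  \end{enumerate}
\end{lemma}

\begin{proof}
  The groups $\R$ and $\SLt$ act faithfully on the line by increasing maps, so they have no non-trivial compact subgroups. Thus (i) implies~(ii). If~(iii) holds, then $k$ and the preimages of the circles in $L$ generate $G$, which gives~(i).

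  Suppose that~(iii) fails for $L$. The span $\mathfrak n$ of the Lie algebras of circle subgroups is a proper ideal. Let $\mathfrak h$ be the quotient of $\mathfrak l$ by a maximal proper ideal containing $\mathfrak n$, and let $H$ be the corresponding simply connected group. The fundamental group of $L$ is generated by loops in a maximal torus, whose Lie algebra lies in $\mathfrak n$. Hence $\mathfrak l\to\mathfrak h$ integrates to a surjection $L\to H$.

  Either $H=\R$ or $\mathfrak h$ is simple. In the second case, a copy of $\mathfrak{su}(2)$ in $\mathfrak h$ would lift to $\mathfrak l$ by Levi's Theorem. The lift would generate a compact subgroup and thus lie in $\mathfrak n$, which is impossible. So $\mathfrak k$ is abelian in a Cartan decomposition $\mathfrak h=\mathfrak k\oplus\mathfrak p$. As $\mathfrak k$ acts faithfully and irreducibly on $\mathfrak p$ by skew-symmetric maps, $\dim\mathfrak p\le2$ and $\dim\mathfrak k\le1$. Therefore $H=\SLt$, and~(ii) fails.
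\end{proof}

\begin{proof}[Proof of the sufficiency in Theorem~\ref{the:main}(b)]
  For the circle group, take $\eta<1$ in Proposition~\ref{pro:two}. Then $\delta_1-\psi_G$ is invertible in the algebra of measures, so that~\eqref{eq:one} holds in any smooth representation.

  In general, we pass to the Lie group $L$ in~\eqref{eq:reduction}. By Lemma~\ref{lem:structure}, there are circles $K_1,\dots,K_d\subseteq L$ whose Lie algebras decompose $\mathfrak l$ as a direct sum. Apply the first step to these circles in turn. We get $S\subseteq\mu_1*\dots*\mu_d*T$, where $T$ is bounded and $\mu_j$ is a smooth density on $K_j$ supported as close to $1$ as we wish. The product map $K_1\times\dots\times K_d\to L$ is a diffeomorphism near the identity. Hence $\mu_1*\dots*\mu_d$ belongs to $\DD(L)$ and has small support.
\end{proof}

\section{Supports of convolutions}

The theorem of supports of Titchmarsh and Lions states that the convex hull of $\supp(\mu*\nu)$ is the sum of the convex hulls of $\supp\mu$ and $\supp\nu$ for compactly supported measures on $\R^d$ (\cite[Theorem~4.3.3]{Hormander}). We show that an approximate form of it survives small holomorphic perturbations of the addition, uniformly in $\mu$ and $\nu$. Then we rescale the group law of $\SLt$ so that it becomes such a perturbation.

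We write $\xi\cdot x$ for the bilinear product on $\C^d$, $B$ for the closed Euclidean unit ball and $|E|$ for the Lebesgue measure of $E\subseteq\C^d$.

\subsection{Entire functions that resemble exponentials}

The idea of approximating an entire function by an elementary one near a maximum point comes from Wiman--Valiron theory (\cite{Hayman}). To find many such points we slide paraboloids, as in the Alexandrov--Bakelman--Pucci estimate (\cite{CC,Savin}).

\begin{lemma}\label{lem:contact}
  For each $d$ there is a constant $M$ with the following property. Let $F$ be entire on $\C^d$, $\Lambda>0$ and $u\defeq\Lambda^{-1}\log|F|$. Suppose $u(0)\ge-1$ and $u(\zeta)\le2|\zeta|$ for all $\zeta$. Then there are a compact set $E\subseteq B$ with $|E|\ge\frac34|B|$ and an $M$-Lipschitz map $X\colon\C^d\to\C^d$ with $|X|\le M$ such that
  \[
  u(\zeta)\ge-M,\qquad
  u(\zeta+\eta)\le u(\zeta)+\re\bigl(X(\zeta)\cdot\eta\bigr)+M|\eta|^2
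  \]
  for all $\zeta\in E$, $\eta\in\C^d$.
\end{lemma}

\begin{proof}
  All constants depend only on $d$. Fix $\theta\in(0,1/2)$ with $(1-2\theta)^{2d}\ge3/4$. The function $4-u$ is non-negative on $2B$. Its mean there is at most $5$ because $u$ is subharmonic. So each ball of radius $\theta$ with center in $B$ contains a point where $u\ge-C$.

  Let $|a|\le1-2\theta$ and let $\zeta$ be a global maximum point of $w\mapsto u(w)-A|w-a|^2$. Then
  \[
  2|\zeta|-A|\zeta-a|^2\ge u(\zeta)-A|\zeta-a|^2\ge-C-A\theta^2.
  \]
  Fix $A$ so large that this forces $|\zeta-a|\le2\theta$. Let $E$ be the set of all these maximum points, for all such $a$. It is a compact subset of $B$ on which $u\ge-C-A\theta^2$. In particular, $u$ is harmonic near $E$.

  We recover $a$ from $\zeta$ as $a(\zeta)=\zeta-\nabla u(\zeta)/(2A)$. This smooth map sends $E$ onto $(1-2\theta)B$. At points of $E$, its real derivative is symmetric and positive semi-definite and has trace $2d$. So its determinant lies in $[0,1]$. The area formula gives $|E|\ge(1-2\theta)^{2d}|B|$.

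  For $\zeta\in E$ put $X(\zeta)\defeq2A\,\overline{(\zeta-a(\zeta))}$ and
  \[
  p_\zeta(w)\defeq u(\zeta)+\re\bigl(X(\zeta)\cdot(w-\zeta)\bigr)+A|w-\zeta|^2.
  \]
  Maximality means $u\le p_\zeta$. By subharmonicity, the mean of $p_\zeta-u\ge0$ over the ball of radius $s$ around $\zeta$ is at most $As^2$. Let $\zeta,\zeta'\in E$ have distance $s$. The ball of radius $s$ around $\zeta$ lies in the ball of radius $2s$ around $\zeta'$. Hence $|p_\zeta-p_{\zeta'}|$ has mean $O(s^2)$ over the smaller ball. Since $p_\zeta-p_{\zeta'}$ is affine with gradient $2A(a(\zeta')-a(\zeta))$, we get $|a(\zeta)-a(\zeta')|=O(s)$. Thus $X$ is bounded and Lipschitz on $E$. Extend its real components to bounded Lipschitz functions on $\C^d$ and take $M$ large enough.
\end{proof}

\begin{lemma}\label{lem:moments}
  For all $n$ and $M\ge1$ there is $R>M$ with the following property. Let $\Lambda>0$ and let $\kappa$ be a complex measure on the closed polydisk of radius $M$ around $z_0\in\C^n$ with
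  \[
  \int d\kappa=1,\qquad\|\kappa\|\le e^{M\Lambda},\qquad
  \biggl|\int e^{\Lambda\eta\cdot(z-z_0)}\,d\kappa(z)\biggr|\le e^{M\Lambda|\eta|^2}
  \quad\text{for all $\eta\in\C^n$.}
  \]
  Let $q$ be holomorphic near the closed polydisk of radius $R$ around $z_0$, with $|q|\le1$ there, $q(z_0)=0$ and $dq(z_0)=0$. Then $|\int e^{\Lambda q}\,d\kappa|\ge1/2$.
\end{lemma}

\begin{proof}
  Write $e^{\Lambda q(z)}=\sum c_\alpha(z-z_0)^\alpha$ and $m_\alpha\defeq\int(z-z_0)^\alpha\,d\kappa$. The integral equals $1+\sum_{\alpha\ne0}c_\alpha m_\alpha$. Let $k\defeq|\alpha|\ge1$. The Schwarz Lemma gives $|q|\le(\rho/R)^2$ on the polydisk of radius $\rho\le R$.

  If $k\le\Lambda$, apply Cauchy's estimate to $e^{\Lambda q}$ with radius $R\sqrt{k/\Lambda}$, and to the Laplace transform of $\kappa$ with radius $\sqrt{k/\Lambda}$. Since $\alpha!\le k^k$, we obtain
  \[
  |c_\alpha|\le e^kR^{-k}(\Lambda/k)^{k/2},\qquad
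  |m_\alpha|\le e^{nMk}(k/\Lambda)^{k/2}.
  \]
  If $k>\Lambda$, then $|c_\alpha|\le e^\Lambda R^{-k}\le e^kR^{-k}$ and $|m_\alpha|\le e^{M\Lambda}M^k\le(Me^M)^k$. In both cases, $|c_\alpha m_\alpha|\le(C/R)^k$ with $C=C(n,M)$. The sum over $\alpha\ne0$ is at most $(1-C/R)^{-n}-1$, which is at most $1/2$ for large $R$.
\end{proof}

\subsection{Perturbations of the addition}

\begin{proposition}\label{pro:stable}
  For each $d$ there are $R>2$ and $\epsilon>0$ with the following property. Let $m$ be a holomorphic map from the polydisk of radius $3R$ around $0\in\C^d\times\C^d$ to $\C^d$ that is real at real points and satisfies $|m(x,y)-x-y|\le\epsilon$. Let $\mu_1,\mu_2$ be complex measures on $\{x\in\R^d\mid|x|\le2,\ x_1\le0\}$ whose supports contain $0$. Then the support of $m_*(\mu_1\otimes\mu_2)$ meets $\{x_1>-1/2\}$.
\end{proposition}

\begin{proof}
  Take $M$ from Lemma~\ref{lem:contact}, take $R$ from Lemma~\ref{lem:moments} for the data $2d$ and $2M+4$, and put $L\defeq4M+14$. We shall choose $\epsilon\le1$ small in terms of $d$. All constants implied by $O(\epsilon)$ depend only on $d$. Normalize $\|\mu_1\|=\|\mu_2\|=1$.

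  First we choose an exponential weight. By the theorem of supports, the maximum of $x_1$ on the support of the ordinary convolution $\sigma\defeq\mu_1*\mu_2$ is $0$. By injectivity of the Fourier transform, there is $\xi\in\R^d$ such that the image $\sigma'$ of $e^{i\xi\cdot x}\sigma$ under $x\mapsto x_1$ does not vanish on $(-1/L,0]$. The Phragm\'en--Lindel\"of and Paley--Wiener Theorems give the classical formula
  \[
  \limsup_{s\to+\infty}\frac1s\log\biggl|\int e^{st}\,d\sigma'(t)\biggr|=\max\supp\sigma'.
  \]
  Hence there is $\Lambda\ge\max\{1,|\xi|\}$ such that $|\int e^{\Lambda\omega\cdot x}\,d\sigma|\ge e^{-\Lambda}$ for $\omega\defeq Le_1+i\xi/\Lambda$. Notice that $|\omega|\le L+1$. Put
  \[
  F_j(\zeta)\defeq\int e^{\Lambda(\omega+\zeta)\cdot x}\,d\mu_j(x),\qquad j=1,2.
  \]
  We have $|F_j(\zeta)|\le e^{2\Lambda|\zeta|}$ and $|F_1(0)F_2(0)|\ge e^{-\Lambda}$. So Lemma~\ref{lem:contact} applies to both functions and yields sets $E_j$ and maps $X_j$.

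  Next we match a point of $E_1$ with a point of $E_2$. For $\zeta\in B$ and $z=(x,y)$, let $h_\zeta(z)\defeq(\omega+\zeta)\cdot(m(x,y)-x-y)$. Consider the equation
  \begin{equation}\label{eq:match}
    (\zeta_1,\zeta_2)=(\zeta,\zeta)+dh_\zeta\bigl(X_1(\zeta_1),X_2(\zeta_2)\bigr).
  \end{equation}
  By Cauchy's estimates, the last term is $O(\epsilon)$ and has Lipschitz constant $O(\epsilon)$ in $(\zeta,\zeta_1,\zeta_2)\in B\times\C^d\times\C^d$. For small $\epsilon$, the contraction principle gives a unique solution $(\zeta_1(\zeta),\zeta_2(\zeta))$. The maps $\zeta\mapsto\zeta_j(\zeta)-\zeta$ are $O(\epsilon)$ and have Lipschitz constant $O(\epsilon)$. Thus $\zeta\mapsto\zeta_j(\zeta)$ embeds $B$ in $(1+O(\epsilon))B$, and its inverse has Lipschitz constant $1+O(\epsilon)$. So the set of $\zeta\in B$ with $\zeta_j(\zeta)\notin E_j$ has measure at most $(1/4+O(\epsilon))|B|<|B|/2$. We can therefore fix $\zeta\in B$ with $\zeta_1\in E_1$ and $\zeta_2\in E_2$.

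  Let $z_0\defeq(X_1(\zeta_1),X_2(\zeta_2))$ and let $q$ be the difference between $h_\zeta$ and its first order Taylor polynomial at $z_0$. Equation~\eqref{eq:match} gives
  \[
  (\omega+\zeta)\cdot m(x,y)=(\omega+\zeta_1)\cdot x+(\omega+\zeta_2)\cdot y+c+q(x,y)
  \]
  with $c=h_\zeta(z_0)-dh_\zeta(z_0)\cdot z_0$. For small $\epsilon$ we have $|c|\le1$, and $|q|\le1$ on the polydisk of radius $R$ around $z_0$. Define
  \[
  \kappa\defeq\frac{e^{\Lambda(\omega+\zeta_1)\cdot x}\mu_1}{F_1(\zeta_1)}\otimes\frac{e^{\Lambda(\omega+\zeta_2)\cdot y}\mu_2}{F_2(\zeta_2)}.
  \]
  This measure has integral $1$ and norm at most $e^{(2M+4)\Lambda}$. It lives on the polydisk of radius $M+2$ around $z_0$. Lemma~\ref{lem:contact} bounds $|\int e^{\Lambda\eta\cdot(z-z_0)}\,d\kappa|$ by $e^{M\Lambda|\eta|^2}$. Hence Lemma~\ref{lem:moments} yields
  \[
  \biggl|\int e^{\Lambda(\omega+\zeta)\cdot m}\,d(\mu_1\otimes\mu_2)\biggr|
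  =\biggl|e^{\Lambda c}F_1(\zeta_1)F_2(\zeta_2)\int e^{\Lambda q}\,d\kappa\biggr|
  \ge\tfrac12e^{-(2M+1)\Lambda}.
  \]
  The measure $m_*(\mu_1\otimes\mu_2)$ has norm at most $1$ and lives on $\{|x|\le5\}$. If it were supported in $\{x_1\le-1/2\}$, the left hand side would be at most $e^{(5-L/2)\Lambda}=e^{-(2M+2)\Lambda}$. This is impossible because $\Lambda\ge1$.
\end{proof}

\subsection{The universal covering group of $\mathrm{SL}_2(\R)$}

The group $\SLt$ consists of the lifts to $\R$ of the orientation preserving M\"obius transformations of the projective line. Each function $M_\mu$ is an increasing homeomorphism of $\R$. As the maximum of a compact family of smooth functions, it is locally the sum of a convex and a smooth function. So it is differentiable outside a countable set.

\begin{proof}[Proof of Theorem~\ref{the:supports}]
  Every $g\in\supp(\mu*\nu)$ satisfies $g\le M_\mu\circ M_\nu$. Let $x$ be such that $M_\nu$ is differentiable at $x$ and $M_\mu$ is differentiable at $y\defeq M_\nu(x)$. This excludes only countably many points. By continuity, it suffices to find $g\in\supp(\mu*\nu)$ with $g(x)=M_\mu(y)$.

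  Choose $g_1\in\supp\mu$ and $g_2\in\supp\nu$ with $g_1(y)=M_\mu(y)$ and $g_2(x)=y$. Any $g\in\supp\nu$ with $g(x)=y$ has derivative $M_\nu'(x)$ at $x$, and similarly for $\mu$. Choose $c_0$ with $c_0(0)=x$ and put $c_1\defeq g_2c_0$, $c_2\defeq g_1c_1$. Replace $\mu$ by $\delta_{c_2^{-1}}*\mu*\delta_{c_1}$ and $\nu$ by $\delta_{c_1^{-1}}*\nu*\delta_{c_0}$. Now both supports contain $1$, all their elements satisfy $g(0)\le0$, and those with $g(0)=0$ satisfy $g'(0)=1$. We must show that some element of $\supp(\mu*\nu)$ fixes $0$. Suppose that none does.

  Let $I\ni0$ be the interval that lifts the affine chart of the projective line. We use the affine coordinate $s$ on $I$. The stabilizer of $0$ is connected and maps isomorphically onto the stabilizer in $\mathrm{PSL}_2(\R)$. Hence the elements with $g(0)\in I$ have coordinates $(t,a,n)\in\R^3$, defined by
  \[
  g(s)=t+\frac{e^as}{1-ns}\qquad\text{for $s$ near $0$.}
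  \]
  For $|n_1t_2|<1$, the chain rule shows that the product of $(t_1,a_1,n_1)$ and $(t_2,a_2,n_2)$ is
  \begin{equation}\label{eq:law}
    \Bigl(t_1+\frac{e^{a_1}t_2}{1-n_1t_2},\;
    a_1+a_2-2\log(1-n_1t_2),\;
    n_2+\frac{e^{a_2}n_1}{1-n_1t_2}\Bigr).
  \end{equation}

  For small $\tau>0$, let $\mu_\tau$ and $\nu_\tau$ be the restrictions of $\mu$ and $\nu$ to $\{g(0)>-\tau\}$. By compactness and our normalization, their supports lie in a box
  \[
  -\tau\le t\le0,\qquad|a|\le\alpha(\tau),\qquad|n|\le N,
  \]
  where $N\ge1$ is fixed and $\alpha(\tau)\to0$ for $\tau\to0$. We may assume $\alpha(\tau)\ge\sqrt\tau$. Write
  \[
  \mu_\tau*\nu_\tau=\mu*\nu-(\mu-\mu_\tau)*\nu-\mu_\tau*(\nu-\nu_\tau).
  \]
  For small $\tau$, all three terms on the right are supported in $\{g(0)\le-\tau/2\}$. For the first one this is our assumption, and for the second one it is clear. For the third one it holds because each $g=(t,a,n)\in\supp\mu_\tau$ satisfies $g(-\tau)\le-e^a\tau/(1+n\tau)\le-\tau/2$.

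  Now pass to the coordinates $(t/\tau,a/\alpha(\tau),n/N)$. Then $\mu_\tau$ and $\nu_\tau$ satisfy the hypotheses of Proposition~\ref{pro:stable} with $d=3$. Since $\tau$, $\alpha(\tau)$ and $\tau/\alpha(\tau)$ tend to $0$, the rescaled law~\eqref{eq:law} is holomorphic on any given polydisk in $\C^6$ for small $\tau$ and converges uniformly there to the addition. So $\supp(\mu_\tau*\nu_\tau)$ meets $\{t>-\tau/2\}$ for small $\tau$. This is a contradiction.
\end{proof}

\section{Obstructions to a single summand}

\subsection{Test functions without a common factor}

Let $H$ be $\R$ or $\SLt$, acting faithfully on the line.

\begin{lemma}\label{lem:coprime}
  There are $f_1,f_2\in\DD(H)$ with the following property. If $f_1=\mu*\nu_1$ and $f_2=\mu*\nu_2$ for compactly supported complex measures $\mu,\nu_1,\nu_2$, then $\supp\mu$ is a single point.
\end{lemma}

\begin{proof}
  Choose non-zero $\chi_n\in\DD(H)$ whose supports shrink to $\{1\}$. After multiplication by small scalars, they form a bounded set. Theorem~\ref{the:main}(a) yields $f_1,f_2$ with $\chi_n\in f_1*\DD(H)+f_2*\DD(H)$ for all $n$. If $\mu$ is a common left factor, then $\chi_n=\mu*\rho_n$ for non-zero compactly supported measures $\rho_n$.

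  Define $m_\mu$ like $M_\mu$, with a minimum instead of a maximum. Theorem~\ref{the:supports}, or Titchmarsh's Theorem for $H=\R$, holds for $m_\mu$ as well because the reflection of the line normalizes $H$. Therefore,
  \[
  M_{\chi_n}=M_\mu\circ M_{\rho_n}\ge M_\mu\circ m_{\rho_n}=M_\mu\circ m_\mu^{-1}\circ m_{\chi_n}.
  \]
  Both $M_{\chi_n}$ and $m_{\chi_n}$ converge pointwise to the identity map. Hence $M_\mu\le m_\mu$. That is, all elements of $\supp\mu$ act in the same way on the line.
\end{proof}

So the vector $(f_1,f_2)\in\DD(H)^2$ is not a single product. A compactness argument moves this example to a Fr\'echet space.

\begin{proposition}\label{pro:Frechet}
  There are a smooth representation $W$ of $H$ on a Fr\'echet space and a vector $v\in W$ such that $v\ne f*w$ for all $w\in W$ and all bounded measurable functions $f$ with compact support.
\end{proposition}

\begin{proof}
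  Let $v\defeq(f_1,f_2)\colon H\to\C^2$. Fix a basis $(X_i)$ of the Lie algebra and a compact symmetric neighborhood $K$ of $1$. Put $K^n\defeq\emptyset$ for $n\le0$. We claim that for each $n\ge1$ there is $\epsilon_n>0$ such that $f*w=v$ has no solution with $w$ smooth and
  \begin{equation}\label{eq:bounds}
    \supp f\subseteq K^n,\qquad|f|,\ |w|,\ |X_i*w|\le n,\qquad|w|\le\epsilon_n\text{ outside }K^n.
  \end{equation}
  Otherwise, take solutions with the last bound tending to $0$. Along a subsequence, the functions $f$ converge weak$^*$ in $L^\infty(K^n)$ and the functions $w$ converge locally uniformly. The limits satisfy $f*w=v$ and both have compact support. This contradicts Lemma~\ref{lem:coprime} because $f\,dx$ has no atoms.

  Let $W$ be the Fr\'echet space of smooth functions $w\colon H\to\C^2$ for which the seminorms
  \[
  p_{j,D}(w)\defeq\sup_{n\ge1}\frac n{\epsilon_n}\sup_{x\notin K^{n-j}}|D*w(x)|,
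  \qquad j\ge1,\ D\in\UU(H),
  \]
  are finite. It contains $v$. For $g\in K^l$ we have $p_{j,D}(\delta_g*w)\le p_{j+l,\Ad(g^{-1})D}(w)$. So left translation is locally equicontinuous on $W$. Since $\UU(H)$ acts continuously, Taylor's formula shows that this representation is smooth. If $w\in W$ and $f$ is bounded with compact support, then~\eqref{eq:bounds} holds for large $n$. Hence $f*w\ne v$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{the:main}]
  Suppose that $G_0$ is not generated by compact subgroups. Lemma~\ref{lem:structure} yields a continuous surjection $G_0\to H$. With $k$ as in~\eqref{eq:reduction}, it annihilates the compact subgroup $G_0\cap k$. So it extends to a continuous open surjection $q\colon G_2\to H$ on the open subgroup $G_2\defeq G_0k$.

  Pull the representation $W$ of Proposition~\ref{pro:Frechet} back to $G_2$. A function $f\in\DD(G_2)$ acts on it through $q_*(f\,dx)$, which has a continuous density with compact support. Thus $v\notin f*W$. If $G$ is connected, then $G_2=G$ and we have proved~(c). In general, let $V$ be the smooth representation of $G$ compactly induced from $W$. It contains $W$ as a $G_2$-equivariant direct summand. Hence $v\notin f*V$ for all $f\in\DD(G)$ supported in $G_2$. This proves the necessity in~(b).
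\end{proof}

\subsection{The support condition for disconnected groups}

Let $\Gamma\defeq\{\pm2^n\mid n\in\Z\}$ act on $\R$ by multiplication and let $G\defeq\R\rtimes\Gamma$. Its identity component $\R$ is not generated by compact subgroups.

\begin{proposition}
  Any two elements of $\DD(G)$ lie in $f*\DD(G)$ for some $f\in\DD(G)$. Consequently, any bounded subset of a smooth representation of $G$ lies in $f*T$ for some $f\in\DD(G)$ and some bounded set $T$.
\end{proposition}

\begin{proof}
  The second assertion follows from the first and Theorem~\ref{the:main}(a).

  Let $\mathcal A$ be the algebra of entire functions of exponential type that are $O(e^{C|\lambda|^{1/4}})$ on $\R$ for some $C$. Let $\mathcal N$ be the ideal of those that are $O(e^{-c\sqrt{|\lambda|}})$ for some $c>0$. Form the algebraic crossed product $\mathcal A\rtimes\Gamma$, with $\delta_gF(\lambda)=F(g\lambda)\delta_g$. By the Paley--Wiener Theorem, $\DD(G)$ is the subalgebra of elements whose coefficients decrease rapidly on $\R$.

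  Let $(m_k)$ be an unbounded non-decreasing sequence of integers with $m_k\le k$ and $m_k=0$ for $k<50$. Let $(r_j)$ list each number $2^k$ exactly $m_k$ times, in increasing order. Then $r_j\ge j^4$, so Lemma~\ref{lem:line} provides $P,\varphi,\psi$. Consider
  \[
  \varrho(\lambda)\defeq\frac{P(2\lambda)}{P(\lambda)}=\prod_j\frac{r_j^2+4\lambda^2}{r_j^2+\lambda^2},\qquad\lambda\in\R.
  \]
  Each factor increases with $|\lambda|$, lies between $1$ and $\min\{4,1+3\lambda^2/r_j^2\}$, and exceeds $2$ if $r_j\le|\lambda|$. For $2^k\le|\lambda|<2^{k+1}$ and $k\ge1$, this gives
  \[
  2^{m_1+\dots+m_k}\le\varrho(\lambda)\le|\lambda|^{2m_k+C}
  \]
  with an absolute constant $C$. So $1/\varrho$ decreases rapidly. If $(m_k)$ grows slowly enough, then multiplication by $\varrho$ preserves the rapid decrease of finitely many given functions.

  Define odd functions $\beta,\gamma\in\mathcal N$ and an even function $Y\in\mathcal A$ by
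  \[
  \beta\defeq\lambda\hat\psi,\qquad
  \gamma\defeq\lambda^{-1}(P-1)\hat\psi,\qquad
  Y\defeq\hat\psi^2+\hat\varphi(1+\hat\psi).
  \]
  Then $PY-\beta\gamma=1$, so that $Y=O(1/P)$ on $\R$. The idempotents $p\defeq(1+\delta_{-1})/2$ and $q\defeq1-p$ commute with even functions and are interchanged by odd ones. Hence $u\defeq(P+\gamma)p+(Y+\beta)q$ is invertible with inverse $(Y-\gamma)p+(P-\beta)q$. Put
  \[
  f\defeq u\,(\delta_2p+\delta_{1/2}q)\,u^{-1}.
  \]
  This element is invertible, and modulo $\mathcal N\rtimes\Gamma$ we have
  \begin{align*}
    f&\equiv P(\lambda)Y(2\lambda)\,\delta_2p+Y(\lambda)P(\lambda/2)\,\delta_{1/2}q,\\
    f^{-1}&\equiv P(\lambda)Y(\lambda/2)\,\delta_{1/2}p+Y(\lambda)P(2\lambda)\,\delta_2q.
  \end{align*}
  The coefficients of $f$ decrease rapidly, so that $f\in\DD(G)$. Those of $f^{-1}$ are $O(\varrho)$ and are attached to the four elements $\pm2^{\pm1}$ of $\Gamma$. Given $f_1,f_2\in\DD(G)$, we can therefore choose $(m_k)$ so that $f^{-1}f_1$ and $f^{-1}f_2$ belong to $\DD(G)$.
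\end{proof}

\begin{thebibliography}{99}

\bibitem{CC} L.~A. Caffarelli and X.~Cabr\'e, \emph{Fully nonlinear elliptic equations}, Amer. Math. Soc. Colloq. Publ. 43, 1995.

\bibitem{CDHVZ} S.~Chaves, A.~Debrouwere, A.~Hern\'andez Alvarado, J.~Vindas and R.~Zamora, \emph{Strong factorization theorem for smooth vectors of exponential solvable Lie group representations}, arXiv:2604.20998 (2026).

\bibitem{CGT} J.~Cheeger, M.~Gromov and M.~Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. \textbf{17} (1982), 15--53.

\bibitem{Chernoff} P.~R. Chernoff, \emph{Essential self-adjointness of powers of generators of hyperbolic equations}, J. Funct. Anal. \textbf{12} (1973), 401--414.

\bibitem{DM} J.~Dixmier and P.~Malliavin, \emph{Factorisations de fonctions et de vecteurs ind\'efiniment diff\'erentiables}, Bull. Sci. Math. (2) \textbf{102} (1978), 305--330.

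\bibitem{Dor} G.~Dor, \emph{The Dixmier--Malliavin theorem and bornological vector spaces}, arXiv:2001.05694 (2020).

\bibitem{Garncarek} {\L}.~Garncarek, \emph{The problem of zero divisors in convolution algebras of supersolvable Lie groups}, arXiv:1110.3692 (2011).

\bibitem{GKL} H.~Gimperlein, B.~Kr\"otz and C.~Lienau, \emph{Analytic factorization of Lie group representations}, J. Funct. Anal. \textbf{262} (2012), 667--681.

\bibitem{Hayman} W.~K. Hayman, \emph{The local growth of power series: a survey of the Wiman--Valiron method}, Canad. Math. Bull. \textbf{17} (1974), 317--358.

\bibitem{Hormander} L.~H\"ormander, \emph{The analysis of linear partial differential operators I}, second edition, Springer, 1990.

\bibitem{Meyer} R.~Meyer, \emph{Smooth group representations on bornological vector spaces}, Bull. Sci. Math. \textbf{128} (2004), 127--166. Section numbers refer to the arXiv preprint of 2003.

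\bibitem{MZ} D.~Montgomery and L.~Zippin, \emph{Topological transformation groups}, Interscience, 1955.

\bibitem{Savin} O.~Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations \textbf{32} (2007), 557--578.

\bibitem{Yul} R.~S. Yulmukhametov, \emph{Solution of the Ehrenpreis factorization problem}, Sb. Math. \textbf{190} (1999), 597--629.

\end{thebibliography}

\end{document}
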